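\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\ep}{\varepsilon}
\newcommand{\F}{\mathcal F}
\newcommand{\one}{\mathbf 1}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}

\title[A sextic lower bound for limit cycles]{A sextic lower bound for the number of limit cycles bifurcating from a star-like reversible center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Garc\'{\i}a-Salda\~na, Gasull and Giacomini attached a function $N$ to every polynomial perturbation of a star-like reversible center. They proved that $N$ vanishes on each periodic orbit that persists as a limit cycle. We show that every simple zero of $N$ does produce a hyperbolic limit cycle, and that for systems of degree $n$ the function $N$ can have $cn^6$ simple zeros, where $c>0$ is absolute. Hence the Hilbert number satisfies $\mathcal H(n)\ge cn^6$ for all large $n$. The best previous lower bound was of order $n^4$.
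\end{abstract}

\maketitle

\section{Introduction}

Let $A,B,C,D$ be real polynomials with $C(0,0)=D(0,0)=0$, and consider
\begin{equation}\label{eq:rev}
\dot x=A(x^2,y)+\ep C(x,y),\qquad \dot y=xB(x^2,y)+\ep D(x,y).
\end{equation}
For $\ep=0$, the origin is a \emph{star-like reversible center} if it is a center and $x^2B-yA\neq0$ on the surrounding periodic orbits. In polar coordinates these orbits are $r=f_\rho(\sin\theta)$, with $f_\rho(0)=\rho$. We ask which of them persist as limit cycles, and how many can do so.

\subsection*{Previous results}
The main theorem of Garc\'{\i}a-Salda\~na, Gasull and Giacomini \cite[Theorem 1.3]{GGG} gives a necessary condition. They define a function $N(\rho)$, recalled in Section~\ref{s:N}, and prove that the orbit with parameter $\rho_0$ can persist only if $N(\rho_0)=0$. They ask whether simple zeros of $N$ always give limit cycles.

Let $\mathcal H(n)$ be the supremum of the number of limit cycles over all planar polynomial systems of degree at most $n$. Christopher and Lloyd \cite{CL} proved a lower bound of order $n^2\log n$. This was raised to $n^2\log^2n$ by Qin and Sun \cite{QS}, and to $n^{2.221}$ by Liu, Qin and Sun \cite{LQS}. The best bound known to us is due to Lundberg \cite{Lu}, who perturbed a center to obtain
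\[
\mathcal H(n)\ge\lfloor n/12\rfloor^4\qquad(n\ge24).
\]
As recalled in \cite{Lu}, Gasull \cite[p.~1348]{Ga} suggested that $\mathcal H(n)=O(n^4)$ might hold, and Smale \cite[Problem 13]{Sm} asked whether $\mathcal H(n)\le n^q$ for some $q$. The finiteness of $\mathcal H(n)$ has been announced in \cite{OAI}; we do not use it.

\subsection*{New result}
We raise the exponent from $4$ to $6$, within the setting of \cite{GGG}.

\begin{theorem}\label{t:main}
There are absolute constants $c>0$ and $n_0$ with the following property. For every $n\ge n_0$ there are $V,G,P\in\R[x,y]$ of degree less than $n$, with $V>0$ on $\R^2$, $V$ even in $x$ and $G$ odd in $x$, such that the system
\begin{equation}\label{eq:main}
\dot x=-yV+x(G+\ep P),\qquad \dot y=xV+y(G+\ep P)
\end{equation}
satisfies the following.
\begin{enumerate}
\item[(a)] It has the form \eqref{eq:rev}, and the origin is its only equilibrium. For $\ep=0$ the origin is a nondegenerate star-like reversible center.
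\item[(b)] Its function $N$ has at least $cn^6$ simple zeros.
\item[(c)] For every sufficiently small $\ep\ne0$ it has at least $cn^6$ nested, star-like, hyperbolic limit cycles.
\end{enumerate}
In particular, $\mathcal H(n)\ge cn^6$ for all $n\ge n_0$.
\end{theorem}

Thus $\mathcal H(n)=O(n^4)$ is false, and any exponent in Smale's problem must be at least $6$. The improvement is asymptotic: our constant $c$ is very small, and we have not tried to optimize it.

Part (c) follows from (b) by the next proposition, which answers the question in \cite{GGG}. It amounts to identifying $N$ with the classical Poincar\'e--Pontryagin--Melnikov function. Let $\Pi_\ep$ be the map $r(0)\mapsto r(2\pi)$ of the polar equation of \eqref{eq:rev}.

\begin{prop}\label{p:N}
We have $\Pi_\ep(\rho)=\rho+2\ep N(\rho)+O(\ep^2)$. If $\rho_0$ is a simple zero of $N$, then for small $\ep\neq0$ exactly one limit cycle bifurcates from $r=f_{\rho_0}(\sin\theta)$, and it is hyperbolic.
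\end{prop}

\subsection*{Idea of the proof}
We first build a scalar equation $dw/d\theta=a+\ep b$ whose first-order displacement has about $m^3$ sign changes. Its right-hand side is rational, of bounded degree in $w$ and of trigonometric degree $O(m)$ in $\theta$. Three observations make this possible.
\begin{itemize}
\item Outside its interval of oscillation, a Chebyshev polynomial is given by real powers. A differential equation of bounded degree produces such powers, whatever the exponent.
\item The sum of $m$ equally spaced translates of a trigonometric polynomial with $m^2$ harmonics has only $m$ harmonics. If the polynomial oscillates only on a short interval, we can recover it there by subtracting the other translates, which do not oscillate. This works on $m$ intervals at once, and gives about $m^2$ zeros on each.
\item The periodic sum is needed on all $m$ intervals. These $m$ copies can be produced at total cost $O(m)$, rather than $m^2$ (Lemma~\ref{l:copies}).
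\end{itemize}
We then realize the scalar equation in the plane in degree $O(\sqrt m)$.

This last step adapts Lundberg's degree reduction \cite[Lemma 6]{Lu}. We also use his regular value argument to make the zeros simple. Compositions of power maps are used as return maps in \cite{LQS}, and concentration of a Melnikov integral near an algebraic curve appears in \cite{DT}. Lemma~\ref{l:copies} is in the spirit of Uhlig's mass production theorem for Boolean circuits \cite{Uh}. No result of these papers is needed below.

All implied constants in bounds for lengths, sizes and degrees are absolute. Limits are always taken with $m$ fixed.

\section{Proof of Proposition \ref{p:N}}\label{s:N}

Write $u=\sin\theta$ and $v=\cos\theta$, and put
\begin{gather*}
\sA=A\big((1-u^2)r^2,ur\big),\qquad \sB=B\big((1-u^2)r^2,ur\big),\\
\Delta=(1-u^2)r\sB-u\sA,\qquad \varphi=r(\sA+ur\sB)/\Delta .
\end{gather*}
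Using $v^2=1-u^2$, write $C(rv,ru)=C_0+vC_1$ and $D(rv,ru)=D_0+vD_1$, with $C_i,D_i\in\R[u,r]$. The definition in \cite{GGG} reads
\begin{gather*}
N(\rho)=\int_{-1}^1M_\rho(u)\,e^{-\int_0^uL_\rho}\,du,\\
L_\rho=\frac{S}{(1-u^2)\Delta^2},\qquad
M_\rho=\frac{r\big((1-u^2)r\sB C_1-\sA D_0\big)}{(1-u^2)\Delta^2},
\end{gather*}
where everything is evaluated at $r=f_\rho(u)$ and
\[
S=(1-u^2)\big(\sA_r\sB-\sA\sB_r+2u(1-u^2)\sB^2\big)r^2-4u^2(1-u^2)r\sA\sB-u(1-2u^2)\sA^2 .
\]
Here $\sA,\sB,\sA_r,\sB_r$ are the functions called $A_{0,0},B_{0,0},A_{1,0},B_{1,0}$ in \cite[Theorem 1.3]{GGG}.

The polar equation of \eqref{eq:rev} is
\[
\frac{dr}{d\theta}=v\varphi+\ep g+O(\ep^2),\qquad g=\frac{r(rv\sB C-\sA D)}{\Delta^2}.
\]
The part of $g$ that is even in $v$ equals $(1-u^2)M_\rho$. Differentiating $\varphi$ gives
\[
\Delta^2\varphi_r=r^2(\sA_r\sB-\sA\sB_r)+u(1-u^2)r^2\sB^2-2u^2r\sA\sB-u\sA^2 .
\]
Hence $S=u\Delta^2+(1-u^2)\Delta^2\varphi_r$, that is, $L_\rho=u/(1-u^2)+\varphi_r$.

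Put $J(u)=\partial_\rho f_\rho(u)=\exp\int_0^u\varphi_r$. Then $e^{-\int_0^uL_\rho}=\sqrt{1-u^2}/J(u)$. The variational equation now gives
\begin{equation}\label{eq:mel}
\partial_\ep\Pi_\ep(\rho)\big|_{\ep=0}=\int_0^{2\pi}\frac{g\,d\theta}{J(\sin\theta)}
=2\int_{-1}^1\frac{(1-u^2)M_\rho(u)}{J(u)\sqrt{1-u^2}}\,du=2N(\rho).
\end{equation}
So $(\Pi_\ep(\rho)-\rho)/\ep$ is analytic and equals $2N(\rho)$ at $\ep=0$. At a simple zero $\rho_0$, the implicit function theorem gives a unique nearby fixed point of $\Pi_\ep$. At that point $\Pi_\ep'=1+2\ep N'(\rho_0)+O(\ep^2)\ne1$. \qed

\section{Programs}\label{s:prog}

We introduce a class of finite sums. Section~\ref{s:scalar} will show that they are limits of Melnikov integrals.

A \emph{letter} is one of the increasing maps
\[
w\mapsto\lambda w+\mu\ \ (\lambda>0),\qquad \exp,\qquad\log,\qquad\arctan,\qquad\tan|_{(-\pi/2,\pi/2)} .
\]
The inverse of a letter is a letter. A \emph{word} is a composition of letters, and its \emph{length} is the number of letters. A \emph{table} is a real rational function that is bounded on $\R$. Its degree is the degree of its reduced denominator.

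Fix a finite set $X\subset(0,\pi)$. A \emph{program} consists of eight tables $R_1,\dots,R_8$, possibly zero, and a finite list of instructions. It maintains a word $W$ defined near $X$, initially the identity, and a function $X\to\R$, initially zero. There are three kinds of instruction.
\begin{itemize}
\item \emph{Move.} Replace $W$ by $g\circ W$, where $g$ is a letter defined on $W(X)$.
\item \emph{Add.} Add $\beta/W'$ to the function, where $\beta\in\R$.
\item \emph{Read.} Add $(\one_IR_l)(W)/W'$ to the function. Here $1\le l\le 8$, $I\subset(-2,2)$ is a compact interval, and we require $W(X)\subset(-2,2)\setminus\partial I$. The interval $10l+I$ is the \emph{window} of this read.
\end{itemize}
We impose two rules. First, the windows of successive reads must be pairwise disjoint and in increasing order. Second, the final word must be the identity near $X$. The second rule can always be met by undoing all moves, which at most doubles their number.

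The \emph{output} of a program is the final function. Its \emph{size} is the number of instructions plus the sum of the degrees of the tables. Let $\F(\ell)$ be the closure in $\R^X$ of the set of outputs of programs of size at most $\ell$. Define $\F_0(\ell)$ in the same way, using only programs without reads. Concatenating programs shows that
\begin{equation}\label{eq:sum}
\F(\ell)+\F_0(\ell')\subset\F(\ell+\ell').
\end{equation}

\begin{lemma}\label{l:PL}
Let $\Phi$ be an increasing piecewise affine homeomorphism of $\R$ with $b$ breakpoints. There are words of length $O(b+1)$, defined on $\R$, that converge to $\Phi$ in $C^1_{\rm loc}$ away from the breakpoints.
\end{lemma}

\begin{proof}
For $\lambda>0$, let $\Psi_\lambda(w)=w$ for $w\le0$ and $\Psi_\lambda(w)=\lambda w$ for $w\ge0$. The words
\[
w\mapsto\Lambda^{-1}\log\big((1+e^{\Lambda w})^\lambda-1\big)
\]
have length $9$. As $\Lambda\to\infty$ they converge to $\Psi_\lambda$ in $C^1_{\rm loc}(\R\setminus\{0\})$. If the slope of $\Phi$ is multiplied by $\lambda$ at the breakpoint $w_0$, then $\Phi(w)=\Phi_1(\Psi_\lambda(w-w_0))$. The breakpoints of $\Phi_1$ are the images of the other $b-1$ breakpoints of $\Phi$. Induction on $b$ finishes the proof.
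\end{proof}

\begin{lemma}\label{l:cut}
Let $S$ be defined on an open interval $J$ as a composition of $b\ge1$ maps, each of which is a letter or $w\mapsto-w$. Let $\beta\in\R$. Then the function equal to $\beta/S'$ on $X\cap J$ and to $0$ on $X\setminus J$ belongs to $\F_0(O(b))$.
\end{lemma}

\begin{proof}
For every letter $g$, the map $w\mapsto-g(-w)$ is a word of length at most $4$. This is clear for affine maps, $\tan$ and $\arctan$. For $\exp$ we have $-e^{-w}=\tan(\arctan e^w-\pi/2)$, and inverting this word handles $\log$. Hence $S=\pm W$ on $J$ for a word $W$ of length at most $4b$.

Choose $[p,q]\subset J$ with $X\cap J\subset(p,q)$. Let $\Phi_1$ be the piecewise affine homeomorphism that is the identity on $[p,q]$ and has a slope outside so small that $\Phi_1(X)\subset J$. Let $\Phi_2$ be the one that is the identity on $W([p,q])$ and has slope $\Lambda$ outside. Then $1/(\Phi_2\circ W\circ\Phi_1)'$ equals $1/W'$ on $X\cap J$, and tends to $0$ on $X\setminus J$ as $\Lambda\to\infty$. No point of $X$ meets a breakpoint. So we may approximate $\Phi_1$ and $\Phi_2$ by Lemma~\ref{l:PL} and use one add instruction.
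\end{proof}

\section{Cubically many sign changes}\label{s:cubic}

A \emph{sign change} of a function on $X$ is a pair of consecutive points of $X$ at which its values have negative product.

\begin{prop}\label{p:cubic}
For every $m\ge2$ there are a finite set $X\subset(0,\pi)$ and a function $F\in\F(O(m))$ with at least $m^3-m$ sign changes.
\end{prop}

\subsection*{The function $F$}
Put $K=2m^2$ and $\alpha=3^{-m}/m$. Let $U_{K-1}$ be the Chebyshev polynomial of the second kind, and define
\[
q(z)=(z^2-1)U_{K-1}(z),\qquad z(\xi)=\frac{\sin\xi}{\sin\alpha},\qquad T(\xi)=\frac{q(z(\xi))}{\cos\xi}.
\]
The polynomial $q$ is odd, so $T$ is odd and $\pi$-periodic. In $(0,1)$ the polynomial $q$ has the $m^2-1$ simple zeros $\cos(j\pi/K)$, $1\le j<m^2$. We can therefore choose $0<s_1<\dots<s_{m^2}<\alpha$ at which $T$ takes nonzero values of alternating sign. Set
\[
X=\Big\{\frac{\pi i}m+s_k:\ 0\le i<m,\ 1\le k\le m^2\Big\},\qquad F\Big(\frac{\pi i}m+s_k\Big)=T(s_k).
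\]
Then $F$ has at least $m(m^2-1)$ sign changes. It remains to prove that $F\in\F(O(m))$.

Let $\gamma=q(1/\sin\alpha)$. The odd polynomial $q(u/\sin\alpha)-\gamma u$ has degree $K+1$ and vanishes at $u=\pm1$, so it is divisible by $1-u^2$. It follows that
\[
T_0(\xi):=T(\xi)-\gamma\tan\xi
\]
is an odd, $\pi$-periodic trigonometric polynomial of degree at most $K$. Thus $T_0$ is a linear combination of the functions $\sin2k\xi$ with $1\le k\le m^2$. Summing over translations by multiples of $\pi/m$ leaves only the terms with $m\mid k$:
\begin{equation}\label{eq:E}
\sum_{j=0}^{m-1}T_0\Big(\xi-\frac{\pi j}m\Big)=E(m\xi),\qquad\text{where } E(\vartheta)=\sum_{k=1}^me_k\sin2k\vartheta,\quad e_k\in\R.
\end{equation}

Let $\Omega=\{\xi:|\sin\xi|>\sin\alpha\}$, and take $\xi=\pi i/m+s_k\in X$. We have $0<s_k<\alpha<\pi/(2m)$. So each point $\xi-\pi j/m$ lies in $(-\pi,\pi)$ and is not a multiple of $\pi/2$, and it belongs to $\Omega$ exactly when $j\ne i$. Therefore \eqref{eq:E} gives
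\begin{equation}\label{eq:key}
F(\xi)=E(m\xi)+\sum_{j=0}^{m-1}\big(\gamma\tan-\one_\Omega T\big)\Big(\xi-\frac{\pi j}m\Big)\qquad(\xi\in X).
\end{equation}
By \eqref{eq:sum}, Proposition~\ref{p:cubic} follows from the next two lemmas.

\begin{lemma}\label{l:far}
Each of the $m$ terms of the sum in \eqref{eq:key} belongs to $\F_0(O(1))$.
\end{lemma}

\begin{proof}
On $(0,\pi/2)$ we have $\tan=1/(\log\sin)'$. On $(\alpha,\pi/2)$ we have $z>1$, and we put $\zeta=z+\sqrt{z^2-1}$. Then
\[
\frac{\zeta'}{\zeta}=\frac{\cos\xi}{\sin\alpha\,\sqrt{z^2-1}},\qquad \zeta^K-\zeta^{-K}=2\sqrt{z^2-1}\;U_{K-1}(z).
\]
Consequently
\[
T=-\frac{K}{2\sin\alpha}\left(\frac1{(\zeta^K)'}+\frac1{(\zeta^{-K})'}\right)\qquad\text{on }(\alpha,\pi/2).
\]
Next we use the identities
\[
\sin\xi=\big(1+(\tan\xi)^{-2}\big)^{-1/2},\qquad
\zeta=1+\frac{2}{\sqrt{1+2/(z-1)}-1},\qquad w^\lambda=\exp(\lambda\log w).
\]
They show that $\log\sin$ and $\zeta^{\pm K}$ are compositions of letters and reflections. The number of factors is bounded independently of $K$ and $\alpha$.

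By oddness and $\pi$-periodicity, we get representations of the same kind on the other three quarters of $(-\pi,\pi)$. So each term in the sum is itself a sum of at most twelve functions to which Lemma~\ref{l:cut} applies with $b=O(1)$.
\end{proof}

\begin{lemma}\label{l:copies}
For arbitrary real $e_1,\dots,e_m$, the function $\xi\mapsto E(m\xi)$ on $X$ belongs to $\F(O(m))$.
\end{lemma}

\begin{proof}
Write a point of $X$ as $\xi=(\pi i+\vartheta)/m$, with $0\le i<m$ and $0<\vartheta<3^{-m}$. Then $E(m\xi)=E(\vartheta)$. For $0\le j<m$ put
\[
a_j=-3^{-j},\qquad I_j=\big[\tfrac12\,3^{-j},\,3^{-j}\big].
\]
The intervals $I_j$ are pairwise disjoint. All the numbers $\vartheta+a_i$ and $\vartheta+a_i-a_j$ lie in $(-1,1)$. Moreover,
\begin{equation}\label{eq:windows}
\vartheta+a_i-a_j\in\operatorname{int}I_j\ \text{ if }j<i,\qquad \vartheta+a_i-a_j\notin I_j\ \text{ if }j\ge i .
\end{equation}
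Indeed, this number lies in $(\frac23\,3^{-j},3^{-j})$ in the first case, and is less than $3^{-m}\le\frac13\,3^{-j}$ in the second.

\emph{Step 1: an identity.} Fix $\kappa>0$ and define
\[
\widetilde E(\vartheta)=-\sum_{k=1}^m\frac{e_k}{4k^2}\sin2k\vartheta,\qquad
E^*(\vartheta)=\sum_{j=0}^{m-1}\kappa^j\widetilde E(\vartheta-a_j).
\]
Then $\widetilde E''=E$. Both $\widetilde E$ and $E^*$ are $\pi$-periodic trigonometric polynomials of degree at most $2m$.

For small $\mu$ there is an increasing piecewise affine homeomorphism $\Phi_\mu$ with
\[
\Phi_\mu\Big(\frac{\pi i+\vartheta}m\Big)=\vartheta+a_i+\mu\kappa^{-i}\qquad(0\le i<m,\ \ 0\le\vartheta\le3^{-m}).
\]
We can take it to have at most $2m$ breakpoints, none in $X$. For small $\mu$ and $\nu$, define a function on $X$ by
\[
Z(\mu,\nu)=E^*(\Phi_\mu+\nu)-\sum_{j=0}^{m-1}\big(\one_{I_j}\widetilde E\big)\big(\Phi_\mu-a_j+\nu\kappa^j\big).
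\]
By \eqref{eq:windows}, exactly the terms with $j<i$ survive at the point $\xi=(\pi i+\vartheta)/m$. At that point, therefore,
\begin{align*}
\partial_\mu\partial_\nu Z(0,0)
&=\sum_{j=0}^{m-1}\kappa^{j-i}E(\vartheta+a_i-a_j)-\sum_{j<i}\kappa^{j-i}E(\vartheta+a_i-a_j)\\
&=E(\vartheta)+\sum_{j>i}\kappa^{j-i}E(\vartheta+a_i-a_j).
\end{align*}
This tends to $E(\vartheta)$ as $\kappa\to0$. For fixed $\kappa$, the mixed derivative is the limit of
\[
\tau^{-2}\big(Z(\tau,\tau)-Z(\tau,0)-Z(0,\tau)+Z(0,0)\big)\qquad\text{as }\tau\to0 .
\]
The sets $\F(\ell)$ are closed. So it suffices to approximate each function $\beta Z(\mu,\nu)$, $\beta\in\R$, by outputs of programs of size $O(m)$ that use two tables. We then run four such programs in succession, with the tables $(R_1,R_2),\dots,(R_7,R_8)$.

\emph{Step 2: a program for $\beta Z(\mu,\nu)$.} Put
\[
R^*(w)=\beta m(1+w^2)E^*(\arctan w),\qquad R(w)=-\beta m(1+w^2)\widetilde E(\arctan w).
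\]
Each is a polynomial of degree at most $2m$ divided by $(1+w^2)^{m-1}$. If $W=\tan(\Phi_\mu+h)$ for a constant $h$, then $W'=m(1+W^2)$ on $X$. Hence
\[
R^*(W)/W'=\beta E^*(\Phi_\mu+h),\qquad R(W)/W'=-\beta\widetilde E(\Phi_\mu+h).
\]
Consider the following procedure.
\begin{enumerate}
\item Apply $\Phi_\mu$.
\item Move to $\tan(\Phi_\mu+\nu)$, and read $R^*$ on $\tan([-1,1])$.
\item For $j=m-1,m-2,\dots,0$, move to $\tan(\Phi_\mu-a_j+\nu\kappa^j)$ and read $R$ on $\tan(I_j)$.
\item Undo all moves.
\end{enumerate}
Its output is $\beta Z(\mu,\nu)$. Each transition in (3) takes three letters, namely $\arctan$, a translation and $\tan$; the map $\Phi_\mu$ is not applied again. If $R^*$ has index $l$ and $R$ has index $l+1$, the windows are disjoint and increasing.

To turn the procedure into a program, replace $\Phi_\mu$ by a word of length $O(m)$ from Lemma~\ref{l:PL}. Also divide $R^*$ and $R$ by $1+\eta w^2$, with $\eta>0$ small, to make them bounded. At each read, no point of $W(X)$ is an endpoint of the interval. So these changes alter the output by as little as we wish. The size is $O(m)$, independently of the accuracy.
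\end{proof}

\section{From programs to differential equations}\label{s:scalar}

\begin{prop}\label{p:scalar}
Let $X\subset(0,\pi)$ be finite, $\ell\ge1$ and $F\in\F(\ell)$. Then $F$ is a limit in $\R^X$ of functions
\[
\mathcal M(\xi)=\int_{-\pi/2}^{\pi/2}\frac{b(\theta,w(\theta,\xi))}{w_\xi(\theta,\xi)}\,d\theta
\]
obtained as follows.
\begin{enumerate}
\item[(i)] We have $a=Q_1/Q_0$ and $b=Q_2/Q_0$. The $Q_i(\theta,w)$ are polynomials in $w$ of degree at most $41$, whose coefficients are $\pi$-periodic trigonometric polynomials of degree $O(\ell)$.
\item[(ii)] $Q_0$ is positive on $\R^2$ and even in $\theta$, and $Q_1$ is odd in $\theta$.
\item[(iii)] For $\xi$ near $X$, the solution $w(\theta,\xi)$ of $dw/d\theta=a(\theta,w)$, $w(0)=\xi$, exists for all $\theta$ and is $\pi$-periodic.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume that $F$ is the output of a program of size at most $\ell$.

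\emph{Step 1: replacing letters by flows.} For $\Lambda>0$ let
\[
S_{\log}(w)=w+\Lambda\log\frac{w}{1+w/\Lambda},\qquad S_{\arctan}(w)=w+\Lambda\arctan w .
\]
For $g\in\{\log,\arctan\}$, the map $S_g$ is an increasing diffeomorphism from the domain of $g$ onto $\R$, and $S_g'(w)\to1$ as $w\to+\infty$. Consider the four complete vector fields on $\R$
\begin{equation}\label{eq:fields}
1,\qquad w,\qquad \frac1{S_{\log}'}=\frac{w(w+\Lambda)}{w^2+\Lambda w+\Lambda^2},\qquad \frac1{S_{\arctan}'}=\frac{1+w^2}{1+w^2+\Lambda}.
\end{equation}
Every affine letter is a composition of two flow maps of the first two fields. On the domain of $g$, the time-$\tau$ map of $1/S_g'$ is $S_g^{-1}(S_g+\tau)$. Since $(S_g^{-1})'\to1$ at $+\infty$,
\[
\frac{S_g^{-1}(S_g(w)+\tau)-S_g^{-1}(\tau)}{\Lambda}\longrightarrow\frac{S_g(w)}\Lambda\qquad\text{in }C^1_{\rm loc}\text{ as }\tau\to+\infty .
\]
Also $S_g/\Lambda\to g$ in $C^1_{\rm loc}$ as $\Lambda\to\infty$. So $g$ is a $C^1_{\rm loc}$ limit of compositions of three flow maps. Taking inverses gives the same for $g^{-1}$.

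Fix one large $\Lambda$ for the whole program, then a large $\tau$, and replace every letter by its approximation. The conditions on $W(X)$ in the reads are open. So they still hold, the output changes by as little as we wish, and the final map still sends $X$ into $(0,\pi)$. From now on a move is a flow map of one of the fields \eqref{eq:fields}.

\emph{Step 2: assigning times.} At the start, and immediately after each read, insert a translation by $H$ followed by a translation by $-H$. We call these moves \emph{parking} and \emph{unparking}. Choose $H$ so large that, between the two, all values of the current map on $X$ exceed $90$.

Let $\phi_1,\dots,\phi_M$ be the resulting moves, so $M=O(\ell)$. Say that $\phi_k$ is the time-$\tau_k$ map of the field $v_k$. Put $W_k=\phi_k\circ\dots\circ\phi_1$ and $W_0=\mathrm{id}$.

Call a time $t>0$ \emph{bad} if $\pm t-10l\in W_k(X)$ for some sign, some $l\in\{1,\dots,8\}$ and some $k$. There are finitely many bad times. Moving the endpoints of the windows slightly does not change the output, so we may assume that no endpoint is bad. All windows lie in $(8,82)$. Choose disjoint \emph{short intervals} that contain no bad times: one in $(0,1)$, one in $(88,89)$, and one immediately before and one immediately after each window. Assign times $0<t_1<\dots<t_M$ to the moves as follows.
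\begin{itemize}
\item The first parking move occurs in the short interval in $(0,1)$.
\item The moves from an unparking move up to the next read occur in the short interval before the window of that read.
\item The parking move after a read occurs in the short interval after its window.
\item The last unparking move and all later moves occur in the short interval in $(88,89)$.
\end{itemize}
Let $t_0=0$ and $t_{M+1}=\infty$, and put $\omega(t,\xi)=W_k(\xi)$ for $t_k\le|t|<t_{k+1}$.

We claim that, for $\xi\in X$, the equation
\begin{equation}\label{eq:cross}
\omega(t,\xi)=t-10l
\end{equation}
has exactly one solution $t=10l+W(\xi)$ for each read of $R_l$ whose current map $W$ and interval $I$ satisfy $W(\xi)\in I$, and no other solutions. We also claim that neither one-sided limit of $\omega$ satisfies \eqref{eq:cross} at a jump. There are four cases.
\begin{itemize}
\item If $|t|$ lies in a short interval, then $|t|$ is not bad. This case includes all jumps.
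\item If $|t|$ lies before the first short interval or after the last, then $\omega\in(0,\pi)$ and $|t-10l|>8$.
\item While the map is parked, $\omega>90>t-10l$.
\item If $|t|$ lies in a window $10l'+I$, then $|\omega|<2$. So \eqref{eq:cross} forces $t>0$ and $l=l'$, which gives the stated solutions.
\end{itemize}

For each add instruction $\beta/W'$, choose also a time $t'>0$, different from all $t_k$, at which $\omega(t',\cdot)=W$.

\emph{Step 3: smoothing.} Let $p_\eta(t)=\eta/(\pi(t^2+\eta^2))$ be the Poisson kernel. For $\eta,\sigma>0$ put
\begin{align*}
\hat a(t,w)&=\sum_{k=1}^M\tau_k\big(p_\eta(t-t_k)-p_\eta(t+t_k)\big)v_k(w),\\
\hat b(t,w)&=\sum_{\text{adds}}\beta\,p_\sigma(t-t')+\sum_{l=1}^8R_l(t-10l)\,p_\sigma(t-10l-w).
\end{align*}
Let $w(t,\xi)$ solve $dw/dt=\hat a$ with $w(0)=\xi\in X$. It is even in $t$, because $\hat a$ is odd in $t$. We claim that, as $\eta\to0$, the functions $w$ and $1/w_\xi$ stay uniformly bounded for $t\in\R$, and
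\begin{equation}\label{eq:conv}
(w,w_\xi)\to(\omega,\omega_\xi)\qquad\text{whenever }|t|\notin\{t_1,\dots,t_M\}.
\end{equation}

To see this, divide $[0,\infty)$ into $M$ intervals, the $k$th containing $t_k$ in its interior. On the $k$th interval, $\hat a$ equals $\tau_kp_\eta(t-t_k)v_k(w)$ plus an error. For bounded $w$, this error and its $w$-derivative are $O(\eta)/(1+t^2)$. Without the error, the solution follows the flow of $v_k$ for the time $\tau_k\int p_\eta$. This time lies between $0$ and $\tau_k$; it tends to $0$ before $t_k$ and to $\tau_k$ after $t_k$. Since $\int p_\eta\le1$, Gronwall's inequality shows that the error changes $w$ and $\log w_\xi=\int\hat a_w\,dt$ by $O(\eta)$. The claim follows by induction on $k$.

For fixed $\sigma$ and bounded $w$ we have $\hat b=O(1/(1+t^2))$, because the tables are bounded. By \eqref{eq:conv} and dominated convergence,
\[
\int_\R\frac{\hat b(t,w)}{w_\xi}\,dt\longrightarrow\int_\R\frac{\hat b(t,\omega)}{\omega_\xi}\,dt\qquad\text{as }\eta\to0 .
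\]
Now let $\sigma\to0$ on the right, treating each interval on which $\omega$ is constant separately. Each add contributes $\beta/W'$ in the limit. Each solution of \eqref{eq:cross} contributes $R_l(W)/W'$. By Step 2, the limit is exactly the output. So the integral on the left is as close to $F$ as we wish, if we take first $\sigma$ and then $\eta$ small.

\emph{Step 4: degrees.} Put $t=\tan\theta$, $a=(1+t^2)\hat a$ and $b=(1+t^2)\hat b$. The integral becomes $\mathcal M(\xi)$. For every real $h$,
\[
(1+t^2)\,p_\sigma(t-h)=\frac{\sigma/\pi}{(\sin\theta-h\cos\theta)^2+\sigma^2\cos^2\theta},
\]
and this denominator is positive. The same formula holds for $p_\eta$. A translated table of degree $e$ becomes a quotient of two forms of degree $e$ in $(\cos\theta,\sin\theta)$ with positive denominator; here $e$ is necessarily even.

Let $Q(\theta,w)$ be the product of all these denominators and of the two denominators in \eqref{eq:fields}, the latter taken once each. Then $Q>0$, and its degree in $\theta$ is $O(\ell)$. Only ten factors depend on $w$: the two from \eqref{eq:fields} and the eight with $h=10l+w$. So $\deg_wQ\le20$. Put
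\[
Q_0=Q(\theta,w)\,Q(-\theta,w),\qquad Q_1=aQ_0,\qquad Q_2=bQ_0 .
\]
These satisfy (i) and (ii). The solutions starting in $X$ are bounded on $(-\pi/2,\pi/2)$, so they and their neighbors extend to the closed interval. They are even and $a$ is $\pi$-periodic, so they are $\pi$-periodic. This proves (iii).
\end{proof}

\section{Proof of Theorem \ref{t:main}}

Fix $m\ge2$. By Propositions~\ref{p:cubic} and~\ref{p:scalar}, we can choose $X$ and $Q_0,Q_1,Q_2$ so that $\mathcal M$ has at least $m^3-m$ sign changes on $X$. Choose a positive integer $k=O(\sqrt m)$ such that the $Q_i$ have degree at most $2k^2$ in $\theta$.

\emph{Step 1: lowering the degree.} Let $(r,\theta)$ be polar coordinates and put $s=\sin^2\theta=y^2/r^2$. For $\delta>0$, define a new coordinate $w$ by
\begin{equation}\label{eq:tube}
r^2=1+s^k+\delta w .
\end{equation}
Each $Q_i$ is a linear combination of the monomials
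\[
(\sin\theta\cos\theta)^{e}\,s^{kj+h}\,w^p,\qquad e\in\{0,1\},\quad0\le j\le k,\quad 0\le h<k,\quad0\le p\le41 .
\]
Only $e=0$ occurs in $Q_0$, and only $e=1$ occurs in $Q_1$. Replace each such monomial by
\begin{equation}\label{eq:subst}
r^{84k}\Big(\frac{xy}{r^2}\Big)^{e}(r^2-1)^j\,s^h\Big(\frac{r^2-1-s^k}{\delta}\Big)^p,
\end{equation}
and call the result $Q_i^\delta$.

Since $e+h+kp\le42k$, the expression \eqref{eq:subst} is a polynomial in $(x,y)$. Its degree is at most $86k+82$. The polynomial $Q_0^\delta$ is even in $x$, and $Q_1^\delta$ is odd in $x$. In the coordinates $(\theta,w)$, the last factor of \eqref{eq:subst} is $w^p$, and $(r^2-1)^j=(s^k+\delta w)^j$. Therefore
\begin{equation}\label{eq:lim}
r^{-84k}Q_i^\delta\longrightarrow Q_i\qquad\text{as }\delta\to0,
\end{equation}
with all derivatives in $(\theta,w)$, uniformly for bounded $w$.

Define
\[
V_0=2r^{2k+2}Q_0^\delta,\qquad G_0=2k\,xy^{2k-1}Q_0^\delta+\delta r^{2k}Q_1^\delta,\qquad P_0=\delta r^{2k}Q_2^\delta .
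\]
These are polynomials of degree $O(k)$, with $V_0$ even in $x$ and $G_0$ odd in $x$. Since $d(s^k)/d\theta=2k\,xy^{2k-1}/r^{2k}$, the change of variable \eqref{eq:tube} transforms
\begin{equation}\label{eq:polar0}
\frac{dr}{d\theta}=r\,\frac{G_0+\ep P_0}{V_0}\qquad\text{into}\qquad\frac{dw}{d\theta}=\frac{Q_1^\delta+\ep Q_2^\delta}{Q_0^\delta}.
\end{equation}
By \eqref{eq:lim}, the second equation tends to $dw/d\theta=a+\ep b$.

Put $\rho_\xi=\sqrt{1+\delta\xi}$ for $\xi\in X$. For small $\delta$ and $\ep=0$, the solutions with $r(0)$ near $\rho_\xi$ exist on $[0,2\pi]$ and stay in $\{V_0>0\}$. By the parities of $V_0$ and $G_0$, they are symmetric about $\theta=\pi/2$ and about $\theta=3\pi/2$. Hence $r(0)=r(\pi)=r(2\pi)$, and they are periodic.

As $\delta\to0$, the first-order displacement $\partial_\ep w(2\pi)|_{\ep=0}$ tends to $\int_0^{2\pi}b/w_\xi\,d\theta=2\mathcal M(\xi)$. The first-order displacement in $r$ is $\delta/(2\rho_\xi)$ times that in $w$. Fix $\delta$ so small that it has at least $m^3-m$ sign changes along the points $\rho_\xi$.

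\emph{Step 2: making the angular speed positive.} For $\eta>0$ put
\[
V=V_0^2+\eta,\qquad G=V_0G_0,\qquad P=V_0P_0 .
\]
Then $V$ is positive and even in $x$, and $G$ is odd in $x$. So \eqref{eq:main} has the form \eqref{eq:rev}. Since $x\dot y-y\dot x=r^2V$, the origin is its only equilibrium. Its polar equation
\begin{equation}\label{eq:polar}
\frac{dr}{d\theta}=r\,\frac{G+\ep P}{V}
\end{equation}
is analytic everywhere. As $\eta\to0$, this equation converges with all derivatives to the first equation in \eqref{eq:polar0} near the finitely many periodic orbits through the points $\rho_\xi$. Fix $\eta$ so small that the unperturbed solutions through these points still exist on $[0,2\pi]$, and the sign changes persist.

For $\ep=0$, any solution with $0<r(0)\le\max_\xi\rho_\xi$ is trapped between $r=0$ and the outermost of those solutions. It therefore exists on $[0,2\pi]$, and it is periodic by symmetry. So the origin is a star-like reversible center whose period annulus contains all the points $\rho_\xi$. Since $G(0,0)=0$, its linear part is $V(0,0)(-y,x)$. This proves (a). By Proposition~\ref{p:N}, the function $N$ has at least $m^3-m$ sign changes along the points $\rho_\xi$.

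\emph{Step 3: making the zeros simple.} Replace $P$ by $P-\lambda V$, with $\lambda\in\R$. By \eqref{eq:mel} and \eqref{eq:polar}, this replaces $N$ by $N-\lambda N_1$, where
\[
N_1(\rho)=\frac12\int_0^{2\pi}\frac{f_\rho(\sin\theta)}{\partial_\rho f_\rho(\sin\theta)}\,d\theta>0 .
\]
By Sard's theorem, $N/N_1$ has a regular value $\lambda$ so small that all the sign changes persist. Every zero of $N-\lambda N_1$ is then simple, and there are at least $m^3-m$ zeros. By Proposition~\ref{p:N}, the system has at least $m^3-m$ hyperbolic limit cycles for every small $\ep\ne0$. They are $2\pi$-periodic solutions of \eqref{eq:polar}, so they are star-like and nested.

\emph{Step 4: counting.} The polynomials $V,G,P$ have degree $O(k)$. So their degrees are less than $c_0\sqrt m$ for an absolute constant $c_0$. Given $n\ge2c_0$, take $m=\lfloor n^2/c_0^2\rfloor$. Then the degrees are less than $n$, we have $m\ge4$, and
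\[
m^3-m\ \ge\ \frac{m^3}{2}\ \ge\ \frac{n^6}{16\,c_0^6}.
\]
This proves (b) and (c). \qed

\end{document}
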